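\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{notation}[thm]{Notation}
\newtheorem{notterm}[thm]{Notation and Terminology}
\numberwithin{equation}{section}

\begin{document}

\title[Linear syzygies of adjoint bundles]{The optimal rate of growth for linear syzygies of adjoint line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

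\begin{abstract}
Let $A$ be very ample and $B$ nef on a smooth projective variety $X$ of dimension $n$, with $(X,A)\neq(\PP^n,\OO(1))$. Ein and Lazarsfeld proved that $K_X+(n+e)A+B$ satisfies $N_e$. We prove that it satisfies $N_{3e-4}$, for all $e\geq2$ when $n\leq3$, and under an explicit numerical condition in any dimension. The bound is within one of the best possible. In particular $r(K_X+nA)+eA+B$ satisfies $N_{3e-4}$ whenever $r\geq n/2$ and $e\geq2$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\mathbb{C}$. Since the work of Green \cite{green} it has been known that the syzygies of a variety stay linear for more steps as the embedding becomes more positive, and a basic problem is to find the rate at which this happens. The standard general answer is the theorem of Ein and Lazarsfeld \cite{el}: if $A$ is very ample and $B$ is nef on a smooth $n$-fold with $(X,A)\neq(\PP^n,\OO(1))$, then $K_X+(n+e)A+B$ satisfies $N_e$ for $e\geq1$. Bangere and Lacini \cite{bl} obtained the same rate, one step for each copy of $A$, when $A$ is only ample and free.

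Three steps for each copy of $A$ is the most one can hope for. Ottaviani and Paoletti \cite{op} showed that $\OO_{\PP^n}(d)$ fails $N_{3d-2}$ for $n\geq2$ and $d\geq3$, and conjectured that it satisfies $N_{3d-3}$. For arbitrary $n$, Bruns, Conca and R\"omer \cite{bcr} proved $N_{d+1}$, and Vu \cite{vu3}, \cite{vu4} proved the conjecture for $d=3,4$. The same gap appears for secant varieties. Vermeire \cite{ver}, whose approach takes property $N_p$ for $X$ as its input, conjectured $N_{3,3d-5}$ for the secant variety of a Veronese variety. The general theorems now available are asymptotic \cite{clps} or have a much slower rate \cite{lacini}.

We show that the rate three holds for adjoint bundles on every smooth variety.

\begin{thm}\label{intro}
Let $A$ be very ample and $B$ nef on a smooth projective variety $X$ of dimension $n\geq1$, with $(X,A)\neq(\PP^n,\OO(1))$, and let $e\geq2$. Suppose that $n\leq3$, or that
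\[2(e-1)A+2B-(n-2)(K_X+nA)\]
is ample. Then $K_X+(n+e)A+B$ satisfies $N_{3e-4}$.
\end{thm}

This combines Theorem~\ref{main} with Propositions~\ref{numerical} and~\ref{lowdim}; Corollary~\ref{list} lists cases in which it applies. The conclusion cannot be improved to $N_{3e-2}$ (Example~\ref{sharp}). The main step is a vanishing theorem for tensor powers of kernel bundles on projective space (Theorem~\ref{tensor}), which also gives $N_{3d-4}$ for $\OO_{\PP^n}(d)$. We do not reach the expected value $3e-3$, we do not know whether the numerical condition is needed, and the conjecture of \cite{ver} is not proved here.

\begin{notterm}\label{setup}
A very ample line bundle $L$ \textbf{satisfies $N_p$} if the Koszul groups $K_{i,q}(X,L)$ vanish for $i\leq p$ and $q\geq2$. Throughout, $X$ is smooth and projective of dimension $n\geq1$, $A$ is very ample, $(X,A)\neq(\PP^n,\OO(1))$, $B$ is nef, and $e\geq2$. We put
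\[\Lambda=K_X+nA,\qquad L=\Lambda+eA+B.\]
We embed $X$ in $\PP=\PP(W)$, where $W=H^0(A)$, with codimension $c\geq1$ and normal bundle $N$. Twists $(t)$ refer to this embedding. The bundle $E=N(-1)$ is globally generated, $\det E=\Lambda+A$, and there is an exact sequence
\begin{equation}\label{jets}
0\to E^*\to W\otimes\OO_X\to J\to0,
\end{equation}
where $J$ is an extension of $A$ by $\Omega_X\otimes A$.

For a globally generated sheaf $\LL$ on a projective space, $M_{\LL}$ is the kernel of $H^0(\LL)\otimes\OO\to\LL$, and $M_d=M_{\OO(d)}$. In particular $M_L$ is a sheaf on $\PP$, not on $X$. Complexes lie in the bounded derived category, their tensor and exterior powers are derived, and $H^q$ is hypercohomology. A complex is \textbf{built from} a collection of complexes if it is obtained from them by finitely many extensions and passages to direct summands.
\end{notterm}

The hypothesis of Theorem~\ref{intro} is used only through the following vanishing.

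\begin{notation}\label{T}
We say that $L$ satisfies \textbf{condition (T)} if
\[H^i(X,\wedge^iN^*\otimes L^2(t))=0\quad\text{for all even $i\geq2$ and for $t=-1,0$.}\]
\end{notation}

\begin{remark}
Several ingredients have precedents. The use of Le Potier--Sommese vanishing for $E$ comes from \cite{el}. Kernel bundles are filtered by means of a hyperplane in Park's work \cite{park}, and partial regularity of tensor products is studied in \cite{es}. The removal of one variable in Section~\ref{weights} is close to the restriction arguments for matching complexes used in \cite{vu3}.
\end{remark}

\section{Condition (T)}

Fix $2\leq i\leq n$ and $t\geq-1$. Then
\begin{equation}\label{rewrite}
\wedge^iN^*\otimes L^2(t)=K_X\otimes\wedge^iE^*\otimes\det E\otimes D,
\end{equation}
where $D=(n-i+2e-1+t)A+2B$.

\begin{prop}\label{numerical}
If $2(e-1)A+2B-(n-2)\Lambda$ is ample, then $L$ satisfies \textup{(T)}.
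\end{prop}

\begin{proof}
Put $r=n-i+1$. We use Demailly's form of Nakano vanishing \cite[Ch.~VII, \S7]{dem}: if the curvature form of a hermitian bundle $G$ is positive on all nonzero tensors of rank at most $r$ in $T_X\otimes G$, then $H^i(K_X\otimes G)=0$.

Give $E^*$ the metric induced by \eqref{jets}, with second fundamental form $\beta$. The curvature of $\det E$ on a tangent vector $\xi$ is $\|\beta(\xi)\|^2$, the square of the Hilbert--Schmidt norm. The second fundamental form $\beta_i(\xi)$ of $\wedge^iE^*\subset\wedge^iW\otimes\OO_X$ is the extension of $\beta(\xi)$ as a derivation. Diagonalizing $\beta(\xi)^*\beta(\xi)$ shows that its operator norm is at most $\|\beta(\xi)\|$. A tensor of rank at most $r$ can be written as $\sum\xi_j\otimes u_j$, with at most $r$ terms and with the $u_j$ orthonormal. On it the curvature form of $\wedge^iE^*$ takes the value
\[-\Big|\sum\beta_i(\xi_j)u_j\Big|^2\geq-r\sum\|\beta(\xi_j)\|^2.\]
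So $\wedge^iE^*\otimes(\det E)^r$ is semipositive on such tensors. By \eqref{rewrite} it remains to see that
\[D-(r-1)\det E=(t+1)A+2(e-1)A+2B-(n-i)\Lambda\]
is ample. Apart from the nef term $(t+1)A$, this is a convex combination of $2(e-1)A+2B$ and the class in the statement.
\end{proof}

\begin{prop}\label{lowdim}
If $n\leq3$, or if $X$ is an abelian variety, then $L$ satisfies \textup{(T)}.
\end{prop}

\begin{proof}
We may assume $i\leq c$. By \eqref{rewrite} and Serre duality we must show that $H^{n-i}(\wedge^{c-i}E^*\otimes D^{-1})=0$. By \eqref{jets}, $\wedge^{c-i}E^*$ has a right resolution with terms $\wedge^{c-i-s}W\otimes S^sJ$. The bundle $S^sJ$ is filtered by the $S^{s'}\Omega_X\otimes A^s$ with $s'\leq s$. It therefore suffices that
\[H^{n-i-s}(S^{s'}\Omega_X\otimes A^s\otimes D^{-1})=0\quad\text{for }0\leq s'\leq s\leq n-i.\]
In this range $D-sA$ is ample. If $n\leq3$, then $s'\leq1$ and Akizuki--Nakano vanishing applies. If $\Omega_X$ is trivial, Kodaira vanishing applies.
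\end{proof}

The next lemma is where we use that $X\neq\PP$.

\begin{lemma}\label{mult}
The map $W\otimes H^0(\Lambda+B)\to H^0(\Lambda+A+B)$ is surjective. In particular $\Lambda$ is globally generated.
\end{lemma}

\begin{proof}
Use the Koszul complex with terms $\wedge^{j+1}W\otimes\OO_X(K_X+(n-j)A+B)$. By Kodaira vanishing, it is enough that
\[\wedge^{n+2}W\otimes H^n(K_X+B-A)\to\wedge^{n+1}W\otimes H^n(K_X+B)\]
be surjective. The target vanishes unless $B$ is trivial. In that case the dual map is $\wedge^{n+1}W^*\to\wedge^{n+2}W^*\otimes W$, which is injective because $\dim W\geq n+2$. The last assertion follows because $\Lambda+A=\det E$ is globally generated.
\end{proof}

\begin{cor}\label{list}
Condition \textup{(T)} holds in each of the following cases.
\begin{enumerate}
\item $X$ is a curve, a surface, a threefold or an abelian variety.
\item $\tau A-K_X$ is nef and $2(e-1)>(n-2)(n+\tau)$.
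\item $-K_X$ is nef and $e>1+n(n-2)/2$.
\item $L=r\Lambda+eA+B'$, where $r\geq n/2$ is an integer and $B'$ is nef.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is Proposition~\ref{lowdim}, so let $n\geq4$. Part (2) follows from Proposition~\ref{numerical}, and (3) is the case $\tau=0$. For (4), apply Proposition~\ref{numerical} with $B=(r-1)\Lambda+B'$, which is nef by Lemma~\ref{mult}.
\end{proof}

\section{Regularity}

In this section and the next two, $\PP=\PP(W)$ is any projective space of positive dimension. A complex $G$ on $\PP$ is \textbf{regular} if $H^s(G(t))=0$ whenever $s\geq1$ and $s+t\geq0$. A complex $F$ is \textbf{tame} if $H^q(F(b))=0$ whenever $q\geq2$ and $q+b\geq2$.

\begin{lemma}\label{reg}
The following are equivalent:
\begin{enumerate}
\item $G$ is regular;
\item $H^s(G(t))=0$ for $s\geq1$ and $-s\leq t\leq0$;
\item $G$ is built from the complexes $\OO(-u)[v]$ with $0\leq u\leq v$.
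\end{enumerate}
Consequently, tensoring with a regular complex preserves regularity and preserves tameness.
\end{lemma}

\begin{proof}
Only (2)$\Rightarrow$(3) needs an argument. By Beilinson's resolution of the diagonal \cite{bei}, $G$ is built from the complexes $H^s(G(-j))\otimes\Omega^j(j)[j-s]$ with $j\geq0$. By (2), the nonzero ones have $j=0$ and $s\leq0$, or $j\geq1$ and $j-s\geq1$. For $j\geq1$, the Koszul complex resolves $\Omega^j(j)$ with $u$-th term a sum of copies of $\OO(-1-u)$.
\end{proof}

For $d\geq1$, we say that a sheaf $\LL$ has \textbf{level $d$} if $\LL(-1)$ is regular and $S^{d-1}W\otimes H^0(\LL(-d))\to H^0(\LL(-1))$ is surjective. For example, $\OO(d')$ has level $d$ for every $d'\geq d$.

\begin{lemma}\label{level}
If $\LL$ has level $d$, then $M_{\LL}(1)$ is regular, and so is the cone of the natural map $H^0(\LL(-d))\otimes M_d\to M_{\LL}$.
\end{lemma}

\begin{proof}
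The defining sequence of $M_{\LL}$ shows that, for $s\geq1$ and $s+t\geq0$, the only group $H^s(M_{\LL}(t))$ that can be nonzero is $H^1(M_{\LL}(-1))=H^0(\LL(-1))$. The same holds for $M_d$, and by hypothesis the natural map is surjective on this group.
\end{proof}

\begin{lemma}\label{mixed}
Suppose that $M_d^{\otimes a}$ is tame for $0\leq a\leq a_0$, where $a_0\geq0$. Let $\LL_1,\dots,\LL_a$ have level $d$, and let $G$ be regular. Then
\[H^q(M_{\LL_1}\otimes\cdots\otimes M_{\LL_a}\otimes G(b))=0\]
whenever $q\geq2$, $q+b\geq2$ and $a\leq a_0+q+b-2$.
\end{lemma}

\begin{proof}
If $a>a_0$, absorb $M_{\LL_a}(1)$ into $G$ and lower $a$ and $b$ by one. So we may assume $a\leq a_0$. By Lemmas~\ref{level} and~\ref{reg}, the product $\bigotimes M_{\LL_i}\otimes G$ is then built from complexes $M_d^{\otimes a'}\otimes G'$ with $a'\leq a$ and $G'$ regular. These are tame.
\end{proof}

\begin{lemma}\label{easy}
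Let $d,d_1,\dots,d_a\geq1$.
\begin{enumerate}
\item $H^q(M_{d_1}\otimes\cdots\otimes M_{d_a}(b))=0$ if $q\geq1$ and $a\leq q+b$.
\item Let $q\geq2$ and $q+b\geq0$. If $H^{q-1}(M_d^{\otimes a'}(b+d))=0$ for all $a'<a$, then $H^q(M_d^{\otimes a}(b))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\bigotimes(M_{d_i}(1))$ is regular. For (2), tensor the defining sequence of $M_d$ with $M_d^{\otimes(a-1)}(b)$ and induct on $a$.
\end{proof}

\section{Weights}\label{weights}

Outside the range of Lemma~\ref{easy}(1), first cohomology need not vanish. We show that the Schur functors $S_\nu$ occurring in it then have a long first row.

\begin{prop}\label{row}
Let $d\geq2$, $d_1,\dots,d_a\geq d-1$ and $b\geq d$. If $S_\nu W$ occurs in $H^1(\PP,M_{d_1}\otimes\cdots\otimes M_{d_a}(b))$, then $\nu_1+a\geq6d-7$.
\end{prop}

\begin{proof}
Put $\delta=d-1$. For any $b\geq-1$, the cohomology of $\bigotimes M_{d_i}\otimes\OO(b)$ is that of the complex $C(W)$ with
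\[C^j(W)=\bigoplus_{|I|=j}S^{b+d_I}W\otimes\bigotimes_{i\notin I}S^{d_i}W,\qquad d_I=\sum_{i\in I}d_i,\]
where $I\subset\{1,\dots,a\}$. The differential multiplies one of the factors $S^{d_i}W$ into the first factor. This is a complex of polynomial functors in characteristic zero, so we may evaluate it on a purely odd vector space $U$, and this commutes with taking cohomology. Symmetric powers then become exterior powers, and $S_\nu U\neq0$ if and only if $\nu_1\leq\dim U$.

For $f\geq-1$, say that $(w,a,f)$ \emph{occurs} if $H^1(C(U))\neq0$ for $\dim U=w$, for some $d_1,\dots,d_a\geq\delta$ and some $b\geq f$. In this case Lemma~\ref{easy}(1) gives
\[u:=a-f-2\geq0.\]
Since $(\nu_1,a,d)$ occurs, it suffices to prove that every occurring triple with $0\leq f\leq\delta+1$ satisfies
\begin{equation}\label{goal}
w-\delta+u\geq4f-8.
\end{equation}

\emph{Step 1: removing a variable.} Let $(w,a,f)$ occur, with $f\geq0$. Fix a basis of $U$ and a nonzero weight space of $H^1(C(U))$. Some basis vector $\xi$ has weight $g$ there with
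\begin{equation}\label{average}
gw\geq a\delta+f.
\end{equation}
Filter the part of $C(U)$ of $\xi$-weight $g$ by the number of factors $S^{d_i}U$, $i\notin I$, that contain $\xi$. Since $\xi^2=0$, this number is $g$ or $g-1$, and the differential does not increase it. The two graded pieces are sums of complexes of the form $C(U/\xi)$. The first kind has $a-g$ factors and twist $b$, and the second has $a-g+1$ factors and twist $b-1$. Therefore
\begin{equation}\label{step}
(w-1,\,a-g,\,f)\quad\text{or}\quad(w-1,\,a-g+1,\,f-1)\quad\text{occurs.}
\end{equation}
In either case $g\leq u+2$. Set $t=u$ if $g\leq3$ and $t=u-1$ if $g\geq4$, so that $0\leq t\leq u$.

\emph{Step 2: a first inequality.} For $f\geq0$ and real $h$ with $1\leq h\leq(\delta+1)/2$, we claim that
\begin{equation}\label{first}
w-\delta\geq fh-t(h-1).
\end{equation}
If $f=0$, then $g\leq a$, and \eqref{average} gives $w\geq\delta$. If $g\leq2$, then \eqref{average} gives $w-\delta\geq f(\delta+1)/2$. Otherwise we use induction on $w$. Either triple in \eqref{step} gives $w-\delta\geq fh-(u-g+3)(h-1)$, and $u-g+3\leq t$.

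\emph{Step 3: proof of \eqref{goal}.} We again induct on $w$. For $f\leq2$, use \eqref{first} with $h=1$. So let $f\geq3$. If $g\geq5$, either triple in \eqref{step} gives $w-\delta+u\geq4f-13+g$, which is enough. If $g\leq4$, then \eqref{first} with $h=f/2$ gives
\begin{equation}\label{second}
w-\delta+u-(4f-8)\geq\tfrac12(f-4)(f-4-t)+(u-t).
\end{equation}
Suppose that \eqref{goal} fails. Then \eqref{second} forces $f\geq5$ and $t\geq f-3$. Put $g'=\max(g,3)$, so that $u=t+g'-3$. The failure of \eqref{goal}, together with \eqref{average} and $\delta\geq f-1$, gives
\[g'(4f-6-g'-t)\geq g'(w-\delta)\geq(f-1+t)(f-1)+f.\]
Since $t\geq f-3$, we get $g'(3f-3-g')\geq2f^2-5f+4$. For $g'=3$ this reads $f^2-7f+11\leq0$, which is false for $f\geq5$. For $g'=4$ it reads $2f^2-17f+32\leq0$, so $f=5$. The last display then gives $t=2$, and so $u=3$. But now the right side of \eqref{second} is positive, a contradiction.
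\end{proof}

\section{Tensor Powers}

\begin{thm}\label{tensor}
For $d\geq1$ and $0\leq m\leq3d-2$, the bundle $M_d^{\otimes m}$ is tame.
\end{thm}

\begin{proof}
We may assume $\dim\PP\geq2$. We induct on $d$, treating all projective spaces at once. The cases $d=1,2$ follow from Lemma~\ref{easy}, so let $d\geq3$. By induction and Lemma~\ref{mixed}, on any projective space a tensor product $F'$ of $a$ bundles, each equal to $M_{d-1}$ or $M_d$, satisfies
\begin{equation}\label{known}
H^q(F'(b))=0\quad\text{if } q\geq2,\ \ q+b\geq2,\ \ a\leq3d-7+q+b.
\end{equation}

Put $F=M_d^{\otimes m}$. By \eqref{known} and Lemma~\ref{easy}(2), $H^q(F(b))=0$ for $q\geq3$ and $q+b\geq2$. For $b\geq0$ the bundle $\OO(b)$ is regular. So by Lemma~\ref{reg}(3) it remains only to prove that $H^2(F)=0$.

\emph{Step 1: equivariance.} Fix a one-dimensional subspace $\ell\subset W$. Let $P\subset\GL(W)$ be its stabilizer, let $W'=W/\ell$, and let $H=\PP(W')$ be the corresponding hyperplane, with kernel bundles $M_{H,j}$. All sheaves and global maps below are $P$-equivariant, with $\OO(H)=\ell^{-1}\otimes\OO(1)$. All representations are finite dimensional and rational.

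Call an equivariant complex $G$ \emph{negligible} if $H^q(G)=0$ for $q\geq3$ and every $P$-linear map from $H^2(G)$ to a $\GL(W)$-module is zero. By the long exact sequence, an extension of negligible complexes is negligible. We will use the following fact:
\begin{itemize}
\item[$(*)$] If $Y$ is a $\GL(W)$-module and $\nu_1>t$, then $\ell^t\otimes S_\nu W'\otimes Y$ has no nonzero $P$-linear map to a $\GL(W)$-module $Z$.
\end{itemize}
Indeed, such a map would embed $\ell^t\otimes S_\nu W'$ in $Y^*\otimes Z$. This would give a highest weight vector of weight $(t,\nu_1,\nu_2,\dots)$, which is not dominant.

\emph{Step 2: modifying $F$ along $H$.} We have a subbundle $M'=\ell\otimes M_{d-1}$ of $M_d$, and for $j\geq1$ an exact sequence
\begin{equation}\label{restrict}
0\to\ell\otimes S^{j-1}W\otimes\OO_H\to M_j|_H\to M_{H,j}\to0.
\end{equation}
Let $M^-$ be the kernel of $M_d\to M_{H,d}$. It contains both $M'$ and $M_d(-H)$. Let $\Fil_k\subset F$ be the subbundle spanned by the tensors having at least $m-k$ factors in $M'$, and put $b_k=\max(3-k,0)$. Inside $F(3H)$ we have
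\[F\ \subset\ F^\sharp:=\sum_{k=0}^m\Fil_k(b_kH)\ \subset\ \widetilde F:=F+(M^-)^{\otimes m}(3H).\]

We claim that $H^2(F)\to H^2(\widetilde F)$ is an isomorphism. Locally we may write $M_d=Q_1\oplus Q_2$ and $M^-=Q_1\oplus Q_2(-H)$. In $\widetilde F$, a summand of $F$ with $i$ factors $Q_2$ is allowed poles of order $\max(3-i,0)$. Filter $\widetilde F/F$ by the order $s\in\{1,2,3\}$ of the pole, and then by \eqref{restrict}. The graded pieces are sums of copies of $M_{H,d}^{\otimes i}(s)$ with $i\leq3-s$. As $i\leq s+1$, these have no higher cohomology by Lemma~\ref{easy}(1). This proves the claim.

Thus the $\GL(W)$-module $H^2(F)$ is a $P$-linear quotient of $H^2(F^\sharp)$, and it suffices to show that $F^\sharp$ is negligible.

\emph{Step 3: the graded pieces of $F^\sharp$.} Put $\overline M=M_d/M'$. As $b_k$ is nonincreasing in $k$, the bundle $F^\sharp$ has a filtration with quotients $(\Fil_k/\Fil_{k-1})(b_kH)$. Fix $k$, and write $j=m-k$ and $b=b_k$. The $k$-th quotient is a sum of copies of
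\[R\otimes\overline M^{\otimes k},\qquad\text{where } R=\ell^{j-b}\otimes M_{d-1}^{\otimes j}(b).\]
Since $k+b\geq3$, we have $j\leq3d-5+b$. So $H^q(R)=0$ for $q\geq2$ by \eqref{known}.

The snake lemma gives the first of the following sequences, and restricting it to $H$ gives the second:
\begin{gather}
0\to\overline M\to S^dW'\otimes\OO_{\PP}\to\OO_H(d)\to0,\label{bar}\\
0\to\ell\otimes\OO_H(d-1)\to\overline M|_H\to M_{H,d}\to0.\label{barH}
\end{gather}
Apply \eqref{bar} to one factor at a time. This embeds $R\otimes\overline M^{\otimes k}$ in the negligible bundle $R\otimes(S^dW')^{\otimes k}$, with a cokernel filtered by the sheaves
\[(R\otimes\overline M^{\otimes s})|_H\otimes\OO_H(d)\otimes(S^dW')^{\otimes(k-1-s)},\qquad0\leq s\leq k-1.\]
Next filter each $M_{d-1}|_H$ by \eqref{restrict} and each $\overline M|_H$ by \eqref{barH}. The resulting pieces have the form
\[Q=\ell^t\otimes Y\otimes(S^dW')^{\otimes z}\otimes M_{H,d-1}^{\otimes a_1}\otimes M_{H,d}^{\otimes a_2}\otimes\OO_H\big(b+d+r(d-1)\big),\]
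where $Y=(S^{d-2}W)^{\otimes(j-a_1)}$, and where
\[a_2+r+z=k-1,\qquad t=2j-a_1+r-b.\]
It remains to show that each $Q[-1]$ is negligible.

Put $a=a_1+a_2$. Since $a\leq m-1\leq3d-3$ and the twist is at least $d$, \eqref{known} gives $H^q(Q)=0$ for $q\geq2$. Moreover
\[t+a\leq2m-k-b-1\leq2m-4\leq6d-8.\]
By Proposition~\ref{row} on $H$, and since tensoring with $S^dW'$ cannot shorten a first row, $H^1(Q)$ is a sum of modules $\ell^t\otimes S_\nu W'\otimes Y$ with $\nu_1\geq6d-7-a>t$. Now $(*)$ completes the proof.
\end{proof}

\section{Syzygies}

We return to the setting of Notation and Terminology~\ref{setup}. By Kodaira vanishing, $L(1-e)=K_X+(n+1)A+B$ is regular on $\PP$. Together with Lemma~\ref{mult}, this shows that $L$ has level $e$. So Theorem~\ref{tensor} and Lemma~\ref{mixed} control the tensor powers of $M_L$ on $\PP$. To pass from these to the syzygies of $X$, we must account for the sheaves $\mathcal{T}or_i^{\PP}(L,\OO_X)=\wedge^iN^*\otimes L$.

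\begin{lemma}\label{lepotier}
Let $k\geq2$ and $i_1,\dots,i_{k-1}\geq0$, and put $\iota=\sum i_j$. Then
\[L^k\otimes\wedge^{i_1}N^*\otimes\cdots\otimes\wedge^{i_{k-1}}N^*\,[\iota]\]
becomes regular after twisting by $\OO(-k(e-1))$.
\end{lemma}

\begin{proof}
We may assume that all $i_j\leq c$. We have
\[\wedge^iN^*\otimes L=\wedge^{c-i}E\otimes A^{e-1-i}\otimes B.\]
So we must show, for $s\geq1$ and $s+t\geq0$, that
\[H^{s+\iota}\Big(X,\,K_X\otimes\bigotimes_j\wedge^{c-i_j}E\otimes A^{n+1-\iota+t}\otimes B^k\Big)=0.\]
This is clear if $s+\iota>n$. Otherwise $n+1-\iota+t\geq1$. We then apply the theorem of Le Potier and Sommese in the form of \cite[Proposition~1.7]{el}: if $E$ is globally generated of rank $c$ and $D$ is ample, then $K_X\otimes\bigotimes_j\wedge^{c-i_j}E\otimes D$ has no cohomology in degrees greater than $\sum i_j$.
\end{proof}

Let $\mathcal{A}=\OO_{\PP}\oplus L\oplus L^2\oplus\cdots$, a graded algebra on $\PP$. A bounded complex $U$ of vector bundles on $\PP$ with a chain map $U\to L$ has Koszul complexes
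\[\Kos_k(U)=\bigoplus_{j=0}^k\Sym^{k-j}(U[1])\otimes\mathcal{A}_j.\]
In characteristic zero, this construction preserves quasi-isomorphisms. Put $V=H^0(L)$, choose a finite locally free resolution $F_\bullet\to L$ on $\PP$ with $F_0=V\otimes\OO_{\PP}$, and set $\G_k=\Kos_k(F_\bullet)$. Thus $\G_0=\OO_{\PP}$, and $\G_1$ is acyclic.

\begin{prop}\label{errors}
For $k\geq2$, the complex $\G_k[1-k]\otimes\OO(-k(e-1))$ is regular. If $L$ satisfies \textup{(T)}, then $\G_2[-2]$ is also regular.
\end{prop}

\begin{proof}
Consider the complex
\[\bigoplus_{I\subset\{1,\dots,k\}}\Big(\bigotimes_{i\notin I}F_\bullet[1]\Big)\otimes\mathcal{A}_{|I|},\]
whose Koszul differential adds one index to $I$. Its coinvariants under the symmetric group are $\G_k$, so $\G_k$ is a direct summand of it. Filter it by the least element $j$ of $I$. The terms $I=\emptyset$ and $I=\{k\}$ together form the acyclic quotient $F_\bullet[1]^{\otimes(k-1)}\otimes\G_1$. For $j<k$, the graded piece is the following complex on $X$:
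\[\big(F_\bullet|_X[1]\big)^{\otimes(j-1)}\otimes L\otimes\operatorname{Cone}(F_\bullet|_X\to L)^{\otimes(k-j)}.\]
Each of its $k-1$ factors other than $L$ is built, on $X$, from the complexes $\wedge^iN^*\otimes L[i+1]$ with $i\geq0$. The first assertion now follows from Lemma~\ref{lepotier}.

For the second, note that $F_\bullet\otimes F_\bullet\to F_\bullet\otimes L$ is a quasi-isomorphism. Hence $\G_2$ is quasi-isomorphic to the cone of $\Sym^2F_\bullet\to L^2$. The homology sheaves of $F_\bullet\otimes F_\bullet$ are $\wedge^iN^*\otimes L^2$, and the exchange of factors acts on the $i$-th by $(-1)^i$. To see this, resolve $\OO_X$ locally by a Koszul complex with generators $\epsilon_j$; the homology of its tensor square is the exterior algebra on the classes $\epsilon_j\otimes1-1\otimes\epsilon_j$.

It follows that $\G_2[-2]$ is built from the complexes $\wedge^iN^*\otimes L^2[i-1]$ with $i\geq2$ even. We check condition (2) of Lemma~\ref{reg} for these. For $s\geq2$ it follows from Lemma~\ref{lepotier}, since $e\geq2$. For $s=1$ it is exactly (T).
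\end{proof}

\begin{thm}\label{main}
If $L=K_X+(n+e)A+B$ satisfies \textup{(T)}, then $L$ satisfies $N_{3e-4}$.
\end{thm}

\begin{proof}
The bundle $L$ is very ample, because $L(-1)$ is regular. Let $0\leq p\leq3e-4$ and $q\geq2$, and put $m=p+q$. The sheaves $\mathcal{A}_j$ have no higher cohomology, so
\[K_{p,q}(X,L)=H^{-p}\big(\PP,\Kos_m(V\otimes\OO_{\PP})\big).\]
By adding a bounded contractible complex of vector bundles to $V\otimes\OO_{\PP}$, extend the inclusion $V\otimes\OO_{\PP}\to F_\bullet$ to a termwise surjection $U\to F_\bullet$. Its kernel is a complex of vector bundles quasi-isomorphic to $M_L$. Filtering $\Kos_m(U)$ by powers of this kernel gives the graded pieces $(\wedge^{m-k}M_L)[m-k]\otimes\G_k$. Exterior powers are summands of tensor powers, so it suffices to show that
\[H^q\big(M_L^{\otimes(m-k)}\otimes\G_k[-k]\big)=0\quad\text{for }0\leq k\leq m.\]

For $k\leq2$, the complex $\G_k[-k]$ is regular. Since $m-k\leq(3e-2)+q-2$, the group vanishes by Theorem~\ref{tensor} and Lemma~\ref{mixed}.

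For $k\geq3$, Lemma~\ref{level} and Proposition~\ref{errors} show that
\[M_L^{\otimes(m-k)}\otimes\G_k[1-k]\otimes\OO(m-ke)\]
is regular. The group therefore vanishes if $q-1\geq m-ke$, that is, if $p+1\leq ke$. This holds because $p\leq3e-4$.
\end{proof}

\begin{cor}
In each case of Corollary~\ref{list}, $L$ satisfies $N_{3e-4}$. Moreover, $\OO_{\PP^n}(d)$ satisfies $N_{3d-4}$ for all $n\geq1$ and $d\geq2$.
\end{cor}

\begin{proof}
The first statement is Theorem~\ref{main}. For the second, we have $K_{p,q}(\PP^n,\OO(d))=H^q(\wedge^{p+q}M_d)$, and Theorem~\ref{tensor} and Lemma~\ref{mixed} apply.
\end{proof}

\begin{ex}\label{sharp}
Let $X=\PP^1\times\PP^{n-1}$ with $n\geq3$, let $A=\OO(1,1)$, and let $B$ be trivial. Then $L=\OO(n+e-2,e)$. The section ring of $\OO_{\PP^2}(e)$ corresponds to a face of the polytope of $L$, so it is an algebra retract of the section ring of $L$. By \cite{op}, $L$ therefore fails $N_{3e-2}$ for all $e\geq3$.

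Very ampleness of $A$ is also essential. If $A$ is the $g^1_2$ on a hyperelliptic curve of genus $g$, then $K_X+(1+e)A$ has degree $2g+2e$, and it fails $N_{2e}$ by \cite{gl}.
\end{ex}

Theorem~\ref{main} suggests that the conjectures of \cite{op} and \cite{ver} are not special to projective space.

\begin{question}
For $e\geq3$, does $K_X+(n+e)A+B$ always satisfy $N_{3e-3}$, and does its secant variety always satisfy $N_{3,3e-5}$?
\end{question}

\end{document}
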